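\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}

\title[From spinodal decomposition to nucleation]{From spinodal decomposition to nucleation and growth in the stochastic Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60H15, 35K57, 82C26}
\keywords{stochastic Allen--Cahn equation, phase separation, spinodal, pushed fronts, Johnson--Mehl tessellation}

\begin{document}
\begin{abstract}
We consider the equation $\partial_tu=\frac12\Delta u+au+u^3-u^5+\sqrt\eps\,\dot W$ on $\R^d$, started from the unstable state $u\equiv0$. We determine the pattern in which the phases $\pm1$ appear when both the noise and the growth rate $a\ge0$ tend to zero. The noise is space-time white if $d=1$, or spatially correlated in any dimension. There is a transition at $a\asymp1/|\ln\eps|$. Above it, the pattern is the sign of a smooth Gaussian field, as in spinodal decomposition. Below it, the phases are born at the points of a Poisson process and grow into a two-coloured Johnson--Mehl tessellation, although there is no energy barrier. This includes the non-hyperbolic case $a=0$. At the transition, the pattern is given by two competing Hopf--Lax envelopes of the Gaussian field.
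\end{abstract}
\maketitle

\section{Introduction}

\subsection{Preliminaries and main result}
The equation
\[
\partial_tu=\tfrac12\Delta u-F'(u)+\sqrt\eps\,\dot W,
\]
with $F$ an even double well potential, is the Allen--Cahn model \cite{AC} of an order parameter subject to weak thermal noise. There are two classical pictures of how such a system reaches its stable phases. In spinodal decomposition \cite{Ca}, small fluctuations grow everywhere at once, and the pattern is the sign of the Gaussian field that solves the linearized equation. In nucleation and growth \cite{JM}, droplets appear at rare places and expand until they meet. The first picture is associated with unstable initial states. The second is associated with metastable ones; see \cite{SS} for a rigorous treatment in the Ising model. How one turns into the other near the limit of stability, the spinodal, is an old question in physics; see \cite{Bi}.

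The rigorous results we know on patterns arising from an unstable state all confirm the first picture. They go back to A.~De~Masi, A.~Pellegrinotti, E.~Presutti and M.~E.~Vares \cite{DPPV} and to G.~Giacomin \cite{Gi} for spin flip dynamics with fast stirring, and to \cite{DOPT} for Kac potentials. M.~Hairer, K.~L\^e and T.~Rosati \cite{HLR} treated the deterministic Allen--Cahn equation with random initial data in $d\ge2$, including the later motion of the interfaces. S.~Brassesco, G.~Valle and M.~E.~Vares \cite{BVV} treated the equation with space-time white noise in $d=1$.

In all these works $F''(0)$ is a fixed negative number, and it is pointed out in \cite{BVV} that this assumption is essential. For a degenerate maximum in a bounded macroscopic volume, the behaviour is indeed different \cite{CPPV}: the escape time is random on its own scale, a phenomenon called transient bimodality. In infinite volume there is a further difficulty. The equation that governs the escape is then $\partial_tu=\frac12\Delta u+u^3+\dot W$, and stochastic heat equations on the line with such superlinear sources explode instantaneously \cite{FKN}. Explosion under small noise in a bounded interval is studied in \cite{GSS}.

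Our purpose is to find the pattern all the way down to the spinodal. Let $f(u)=u^3-u^5$ and consider
\begin{equation}\label{spde}
\partial_tu=\tfrac12\Delta u+au+f(u)+\sqrt\eps\,\dot W\quad\text{in }\R^d\times[0,\infty),\qquad u(\cdot,0)=0,
\end{equation}
where $a=a(\eps)\ge0$ tends to zero with $\eps$. The stable states are $\pm1+O(a)$. We take $\dot W=\chi*\xi$, where $\xi$ is space-time white noise and the convolution is in space. We consider three cases, each with a scaling exponent $\alpha$.
\begin{itemize}
\item[(N1)] White noise: $d=1$, $\chi=\delta_0$ and $\alpha=1$.
\item[(N2)] Riesz noise: $\chi(x)=|x|^{-(d+\alpha)/2}$ with $0<\alpha<\min(2,d)$.
\item[(N3)] Short range noise: $\chi$ is a smooth, even, compactly supported probability density and $\alpha=d$. In this case only, we assume that $a=\eps^{o(1)}$.
\end{itemize}
Put $\nu=2-\alpha/2$, $\cL=\partial_t-\frac12\Delta$ and $P_t=e^{t\Delta/2}$. Let $Z$ solve \eqref{spde} without the term $f(u)$. It is a H\"older continuous Gaussian field. By a solution of \eqref{spde} we mean $u=Z+w$, where $w$ is a classical solution of
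\begin{equation}\label{weq}
\cL w=aw+f(w+Z),\qquad w(\cdot,0)=0 .
\end{equation}
One is obtained as a limit of Dirichlet problems, because the barrier of Lemma \ref{apriori} gives local bounds that do not depend on boundary data. Our proofs apply to any solution.

We now describe the limits. Let $Y$ be the smooth, centred, stationary Gaussian field on $\R^d$ whose covariance is $(4\pi)^{-d/2}e^{-|r|^2/4}$ in cases (N1) and (N3), and $P_2(\chi*\chi)$ in case (N2). Given arrival times $S^\pm:\R^d\to(-\infty,\infty]$ of the two phases, the pattern at position $r$ and time $\sigma$ is
\[
\mathcal P(r,\sigma)=\mathbf 1\{S^+(r)<\sigma\wedge S^-(r)\}-\mathbf 1\{S^-(r)<\sigma\wedge S^+(r)\}.
\]
Finally, let $\hat a=a+\eps^{1/\nu}$ in cases (N1) and (N2), let $\hat a=a$ in case (N3), and put
\[
c=\frac1{\sqrt6},\qquad \mu=\frac d2\ln\frac1{\hat a\,|\ln\eps|},\qquad \fg=\frac{a^\nu}{\eps|\ln\eps|}.
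\]

\begin{theorem}\label{main}
Assume {\rm(N1)}, {\rm(N2)} or {\rm(N3)}. Let $a\to0$ and $a|\ln\eps|\to\theta\in[0,\infty]$. There are deterministic $T,\delta,\ell$, depending on $\eps$, such that the finite dimensional distributions of
\[
u(\ell r,\,T+\delta\sigma),\qquad (r,\sigma)\in\R^d\times\R,
\]
converge to those of $\mathcal P$, as follows.
\begin{itemize}
\item[\rm(a)] If $\theta=\infty$, then $T\sim|\ln\eps|/(2a)$, $\delta=1/a$, $\ell=\sqrt T$, and
\[
S^\pm(r)=-\ln(\pm Y(r))_+ .
\]
\item[\rm(b)] If $0<\theta<\infty$, the scales are as in {\rm(a)}, and
\[
S^\pm(r)=\min_{r'\in\R^d}\big\{-\ln(\pm Y(r'))_++\sqrt{3\theta}\,|r-r'|\big\}.
\]
In {\rm(a)} and {\rm(b)} the convergence is joint with $a^{-1/2}Z(\ell\,\cdot,T)\to Y$.
\item[\rm(c)] If $\theta=0$, then $\ell=c\delta$ and
\[
S^\pm(r)=\min_{(r',\sigma')\in\Pi^\pm}\{\sigma'+|r-r'|\},
\]
where $\Pi^\pm$ are independent Poisson processes of intensity $dr\,d\Gamma(\sigma)$.
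\begin{itemize}
\item[\rm(c1)] If $\fg\to\infty$, then $\Gamma(\sigma)=e^\sigma$, $T\sim\ln\fg/(2a)$ and $\delta\sim1/(2a\mu)$.
\item[\rm(c2)] If $\fg\to0$, then $\Gamma(\sigma)=e^\sigma$, $T\sim(I/(\eps\mu))^{1/\nu}$ and $\delta\sim T/(\nu\mu)$. The constant $I\in(0,\infty)$ is given by \eqref{defI}.
\item[\rm(c3)] If $\fg\asymp1$, then $T\asymp1/a$ and $\delta\asymp T/\mu$. Every sequence $\eps\to0$ has a subsequence along which the convergence holds, for some $\Gamma$ such that $\ln\Gamma$ is increasing and bi-Lipschitz.
\end{itemize}
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:sign}
Consider the probability that $u(0,T+\delta\sigma)$ has the sign of $Z(0,T)$, and let first $\eps\to0$ and then $\sigma\to\infty$. The limit is $1$ in (a), less than $1$ in (b), and $1/2$ in (c). Thus the linearized equation predicts the pattern if and only if $a|\ln\eps|\to\infty$. This is much stronger than the condition $a^\nu\gg\eps$ of Ginzburg type \cite{Bi}, which says that the noise is small on the scale of the instability.
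\end{remark}

\begin{remark}
For white noise on the line and $a=0$, the escape occurs at the deterministic time $T\sim(3I/(\eps|\ln\eps|))^{2/3}$. Its duration and the length of the domains are of order $T/|\ln\eps|$, whereas the diffusive length is $\sqrt T$. The fraction of space still near $0$ at time $T+\delta\sigma$ is $\exp(-2e^\sigma)$.
\end{remark}

We do not identify the birth rate $\Gamma$ in the narrow window (c3). Part (a) extends the picture of \cite{DPPV,HLR,BVV} to vanishing growth rates. To our knowledge, parts (b) and (c) have no counterpart in the literature.

\subsection{Outline of the proof}
The threshold has a simple explanation. The field $Z$ reaches the size $\sqrt a$, at which the cubic term matters, at a time $T\approx|\ln\eps|/(2a)$. Its correlation length is then $\sqrt T$. Different places escape at times that differ by order $1/a$, and each escape launches a front of speed $c$. The fronts matter as soon as $1/a$ is comparable with $\sqrt T$. The proof has three stages.
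\begin{itemize}
\item[-] {\bf Scaling Stage.} We compare $u$ with an equation whose source is the convex function $u_+^3$. If this equation does not explode, its solution obeys a quantitative bound. If it explodes, $u$ is of order one on a large ball.
\item[-] {\bf Stage I.} We locate the explosions. For $\theta>0$ an ordinary differential equation suffices. For $\theta=0$ explosions are large deviations, and a Poisson limit requires ratios of their probabilities up to a factor $1+o(1)$. The noises that cause no explosion form a convex set, so Ehrhard's inequality gives these ratios without any knowledge of the optimal fluctuation.
\item[-] {\bf Stage II.} We show that each phase invades the state $0$ at speed $c$, and that it is not displaced by the other phase on the time scale $\delta$.
\end{itemize}
These stages occupy Sections \ref{sec:scaling}, \ref{sec:I} and \ref{sec:II}. Standard Gaussian estimates are proved in the Appendix.

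Throughout, we fix finitely many points $(r_i,\sigma_i)$ and a number $S\ge1+\max_i(|r_i|\vee|\sigma_i|)$. The letters $C$ and $c_1$ denote positive constants that may depend on $d,\chi,S$ and may change between occurrences.

\section{Scaling Stage}\label{sec:scaling}

\subsection{The Gaussian term}
For a reference time $T>0$, to be chosen later, put
\[
\Lambda=aT,\qquad b=1+\Lambda,\qquad\tau=T/b,\qquad\gamma^2=\eps T^\nu e^{2\Lambda}/b^2 .
\]
In case (N3) we only use reference times with $\Lambda\to\infty$ and $T=e^{o(\Lambda)}$. The rescaled variables are $z=x/\sqrt T$ and $s=t/T\in[0,\bar s]$, where $\bar s=1+2S/b$. We use the same symbols for $\cL$ and for regions in both sets of variables. Let
\begin{gather*}
k(s)=\sqrt b\,e^{-\Lambda s},\qquad \beta(s)=be^{-2\Lambda(1-s)},\\
m(s)=\tau^{-1/2}e^{-\Lambda(1-s)},\qquad\omega(s)=e^{\Lambda(1-s)_+/10}.
\end{gather*}
Define $X,V,y$ by $Z=m\gamma X$, $w=mV$ and $u=my$. Then
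\begin{gather}
X(z,s)=\int_0^s\!\!\int k(s')\,(P_{s-s'}\chi_T)(z-z')\,\xi(dz',ds'),\label{defX}\\
\cL V=\beta y^3(1-u^2),\qquad y=V+\gamma X.\label{Veq}
\end{gather}
Here $\xi$ is again a white noise, $\chi_T=T^{d/2}\chi(\sqrt T\,\cdot)$ in case (N3), and $\chi_T=\chi$ otherwise. In cases (N1) and (N2), $X$ and $\beta$ therefore depend only on $\Lambda\ge0$. Direct computation gives
\begin{equation}\label{weights}
\int_0^s\beta\omega^3\le2\omega(s)^{-17}\ \ (s\le1),\qquad\int_0^{\bar s}\beta\omega^3\le C,\qquad m\omega\le e^{2S}\tau^{-1/2}.
\end{equation}

Fix a smooth function $0\le\varphi\le1$, equal to $1$ near the origin and supported in the ball of radius $1/2$. Let $X^g$ be given by \eqref{defX} with the kernel multiplied by $\varphi((z-z')/g)$. Its restrictions to sets at mutual distance at least $g$ are independent.

\begin{lemma}\label{gauss}
Let $H$ be one of the fields $X$, $g^{\alpha/2}(X-X^g)$ with $g$ large, or $b(X'-X)/|\Lambda'-\Lambda|$. In the last one, $X'$ is given by \eqref{defX} for another reference time with $|\Lambda'-\Lambda|\le1$, using the same $\xi$. For every cube $Q$ of side $R\ge2$ and every $M\ge0$,
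\[
\bP\Big(\sup_{Q\times[0,\bar s]}|H|/\omega^{1/2}>C\sqrt{\ln R}+M\Big)\le2e^{-M^2/C},
\]
and the variance of $H$ is at most $C\omega$. Moreover, if $\Lambda\to\infty$, then $\sqrt2X(z,1+\sigma/\Lambda)\to Y(z)$ in law, locally uniformly in $(z,\sigma)$.
\end{lemma}

\subsection{An explosive equation}
Let $\Omega$ be a cylinder over a cube, or a cone that shrinks with time. For a continuous input $\zeta$, let $v_\Omega[\zeta]$ be the maximal solution of
\begin{equation}\label{aux}
\cL v=\beta(v+\zeta)_+^3\quad\text{in }\Omega,\qquad v=0\text{ at }s=0\text{ and on the lateral boundary}.
\end{equation}
We write $v_Q[\zeta]$ when $\Omega$ is the cylinder over $Q$. By comparison, $v_\Omega[\zeta]$ is nonnegative, increasing in $\Omega$, and increasing and convex in $\zeta$.

Suppose that $\zeta\le A\omega$. While $v\le A$, the source is at most $8A^3\beta\omega^3$. Hence, by \eqref{weights},
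\begin{equation}\label{early}
v\le16A^3\omega(s)^{-17}\quad\text{for all $s\le1$ at which this bound is at most }A .
\end{equation}
In particular, $v>A$ is possible only at times when $\omega\le C_A$, where $C_A$ denotes a constant that depends also on $A$.

Suppose instead that $\zeta\ge H>0$ on a cube of side $R$ during some time interval. Following Kaplan \cite{Ka}, let $F$ be the average of $v_Q[\zeta]$ against the first Dirichlet eigenfunction. Jensen's inequality gives
\begin{equation}\label{kaplan}
F'\ge-CR^{-2}F+\beta(F+H)^3 .
\end{equation}

We localize with the following form of the maximum principle.

\begin{lemma}\label{local}
Consider the part of $\Omega$ where $|z-z_0|\le g$ and $s_0\le s\le s_1$. Suppose that $D\le D_0$ there, with $D_0\ge0$, and that $D\le0$ at time $s_0$ and on the lateral boundary of $\Omega$. If $\cL D\le\kappa(s)D$ wherever $D>0$, with $\kappa\ge0$, then
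\[
D(z_0,s_1)\le2dD_0\exp\Big(\int_{s_0}^{s_1}\kappa-\frac{g^2}{2d(s_1-s_0)}\Big).
\]
\end{lemma}

\begin{proof}
The function $e^{-\int\kappa}D_+$ is a subsolution of the heat equation. It is thus at most $D_0$ times the probability that Brownian motion travels a distance $g$ within time $s_1-s_0$.
\end{proof}

The next lemma adapts the concave change of unknown of Brezis, Cazenave, Martel and Ramiandrisoa \cite{BCMR}.

\begin{lemma}\label{bound}
Let $|\zeta|\le A\omega$, $A\ge1$ and $0<h\le1$. If $v_Q[\zeta+h\omega]$ has not exploded by time $s_1$, then $v_Q[\zeta]\le C_A/h$ up to time $s_1$.
\end{lemma}

\begin{proof}
Let $\kappa=h/(2A)$ and $v=(1-\kappa)v_Q[\zeta+h\omega]$. Since $(1-\kappa)(\zeta+h\omega)\ge\zeta$, we have $\cL v\ge(1+\kappa)\beta(v+\zeta)_+^3$. For $\rho>0$ put $\vartheta=(1+v^2/\rho^2)^{-1/2}$ and $\bar v=\vartheta v\le\rho$. The map $v\mapsto\bar v$ is concave with derivative $\vartheta^3$, so
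\[
\cL\bar v\ge(1+\kappa)\beta(\bar v+\vartheta\zeta)_+^3 .
\]
If $\zeta\le0$, then $\vartheta\zeta\ge\zeta$. If $\zeta>0$, we use $\vartheta\ge1-\bar v/\rho$ and the bound $\min(\bar v,\zeta)\le C_A$, which follows from \eqref{early}. They give
\[
\bar v+\vartheta\zeta\ge\bar v+\zeta-\bar v\zeta/\rho\ge(1-C_A/\rho)(\bar v+\zeta).
\]
Thus $\bar v$ is a supersolution of \eqref{aux} when $\rho$ is a large multiple of $1/h$.
\end{proof}

The inverse change of unknown turns an explosion into a droplet of the true solution. We call \emph{seed} a ball on which $w\ge c_1$ at some time, and whose radius in the original variables tends to infinity as $\eps\to0$.

\begin{lemma}\label{ignite}
Fix $A\ge1$, and let $h\in(0,1]$ satisfy $\tau h^4\to\infty$. Suppose that on $Q\times[0,s_1]$
\begin{equation}\label{ignhyp}
\gamma|X|\le A\omega,\qquad V\ge-\frac h4,\qquad\int_0^{s_1}\beta\sup_Qy_-^3\,ds\le\frac h4 .
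\end{equation}
If $v_Q[\gamma X-2h\omega]$ explodes by time $s_1$, there is a seed in $Q$ by time $s_1$, with $c_1$ depending on $A$.
\end{lemma}

\begin{proof}
Constants may depend on $A$. Put $\zeta=\gamma X-h\omega$ and
\[
\tilde V=V+\frac h2+\frac{hs}{4\bar s}+\int_0^s\beta\sup_Qy_-^3 .
\]
By \eqref{Veq} and \eqref{ignhyp},
\[
\tilde V>0,\qquad\cL\tilde V>\beta y_+^3(1-u^2),\qquad\tilde V+\zeta\le y\le\tilde V+A\omega .
\]
Let $\kappa=h/(2A)$ and $v=(1+\kappa)v_Q[\zeta-h\omega]$. Then $\cL v\le(1+\kappa)^{-2}\beta(v+\zeta)_+^3$. Let $\rho$ be a large multiple of $1/h$, and let $s_*<s_1$ be the first time at which $\max v=2\rho$.

Define a convex function $\Phi$ by $\Phi(0)=0$ and $\Phi'=\vartheta^3$, where
\[
\vartheta(v)=\min\big\{(1-v^2/\rho^2)_+^{-1/2},\ \vartheta_*\big\},\qquad\vartheta_*^3=e^{-2S}\sqrt\tau/(8\rho).
\]
While $\vartheta<\vartheta_*$ we have $\Phi=\vartheta v$ and $\vartheta^2=1+\Phi^2/\rho^2$. Consequently, for all $v\le2\rho$,
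\[
\vartheta v\le\Phi,\qquad1\le\vartheta\le1+\Phi/\rho,\qquad m\Phi\le1/4 .
\]

We claim that $\tilde V>\Phi(v)$ up to time $s_*$. This holds on the parabolic boundary. At a first contact point, replacing $\Phi$ by its tangent line shows that $\cL\tilde V\le\vartheta^3\cL v$. So it suffices to check that at such a point
\begin{equation}\label{contact}
(1+\kappa)^{-2}(\vartheta v+\vartheta\zeta)_+^3\le y_+^3(1-u^2).
\end{equation}
If $y\le0$, then $\zeta\le0$ and $\vartheta v+\vartheta\zeta\le\Phi+\zeta\le0$, so both sides vanish. Let $y>0$. Then $0<u\le m\Phi+C\tau^{-1/2}\le1/2$. By \eqref{early}, $\min(\Phi,\zeta)\le C$, and hence
\[
\vartheta v+\vartheta\zeta\le\Phi+\zeta+\Phi\zeta_+/\rho\le(1+C/\rho)y\le(1+\kappa)^{1/3}y .
\]
This proves \eqref{contact} if $u^2\le\kappa/2$. If $u^2>\kappa/2$, then $\Phi\ge c_1\sqrt{h\tau}$, which is much larger than $\vartheta_*\rho\asymp h^{-2/3}\tau^{1/6}$. Also $|\zeta|\le C$, by \eqref{early}. Thus $\vartheta v+\vartheta\zeta\le3\vartheta_*\rho\le y/2$, and \eqref{contact} holds again. The claim follows.

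Up to time $s_*$ we have $0\le v\le2\rho$ and $|\cL v|\le Cb\rho^3$. Duhamel's formula over a time $(b\rho^2)^{-1}$, after odd reflection in the faces of $Q$, gives $|\nabla v|\le C\sqrt b\,\rho^2$. So at time $s_*$ we have $v\ge3\rho/2$ on a ball whose radius in the original variables is $c_1h\sqrt\tau\to\infty$. On this ball $\Phi(v)\ge\vartheta_*^3\rho/2\ge c_1\sqrt\tau$. Since $\omega(s_*)\le C$, we also have $m(s_*)\ge c_1\tau^{-1/2}$. Therefore $w\ge m(\Phi(v)-h)\ge c_1$ there.
\end{proof}

\section{Stage I}\label{sec:I}

As a function of the reference time, $\gamma$ satisfies
\begin{equation}\label{dgamma}
\frac{d}{dT}\ln\gamma^2=\frac{\nu+2\Lambda^2/b}{T}\asymp\frac1\tau ,
\end{equation}
where in case (N3) we restrict to $\Lambda\ge d$. If $\theta>0$, we define $T$ by $\gamma^2=2$, and put $\delta=1/a$ and $\ell=\sqrt T$. Then
\begin{equation}\label{scalesab}
\Lambda\sim\tfrac12|\ln\eps|,\qquad\tau\sim\delta,\qquad\ell/(c\delta)\to\sqrt{3\theta}.
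\end{equation}
In the next two subsections we assume that $\theta=0$, so that $\mu\to\infty$. We put
\[
h=\mu^{-11/10},\qquad g=\mu^{4+5/\alpha},\qquad B=g^2 .
\]

\subsection{The probability of an explosion}
We use three Gaussian inequalities. Consider a centred Gaussian measure on a separable Banach space, with Cameron--Martin unit ball $\mathcal B$. Let $\mathcal N$ be the standard normal distribution function, and let $\Psi(K)$ be $\mathcal N^{-1}$ of the measure of $K$.
\begin{itemize}
\item[-] Ehrhard \cite{Eh}: $\Psi(tK_1+(1-t)K_2)\ge t\Psi(K_1)+(1-t)\Psi(K_2)$ for open convex sets $K_1,K_2$ and $0\le t\le1$.
\item[-] Borell \cite{Bo}: $\Psi(K+t\mathcal B)\ge\Psi(K)+t$ for open $K$ and $t\ge0$.
\item[-] Pitt \cite{Pi}: increasing events of a Gaussian field with nonnegative covariances are positively correlated.
\end{itemize}
The use of the first two to study the law of a convex functional is classical; see \cite{Li}.

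Let $Q=[0,B]^d$. Let $K\subset C(Q\times[0,1])$ be the set of inputs $\zeta$ for which $v_Q[\zeta]$ does not explode by time $1$. It is open and convex. Write $X[\psi]$ for \eqref{defX} with $\xi$ replaced by $\psi\in L^2(\R^d\times[0,1])$, and put
\[
p_T(\lambda,h')=\bP(X/\lambda+h'\omega\notin K),\qquad R_T(h')=\inf\{\|\psi\|_2:X[\psi]+h'\omega\notin K\}.
\]

\begin{lemma}\label{ehrhard}
There are positive constants $h_0,R_-,R_+$ such that $R:=R_T(0)\in[R_-,R_+]$ and, uniformly for $\lambda,\lambda'\asymp\sqrt\mu$:
\begin{itemize}
\item[\rm(i)] $-\ln p_T(\lambda,0)\sim R^2\lambda^2/2$;
\item[\rm(ii)] $\ln p_T(\lambda',0)-\ln p_T(\lambda,0)=-(1+o(1))R^2(\lambda'^2-\lambda^2)/2$;
\item[\rm(iii)] $|\ln p_T(\lambda,h')-\ln p_T(\lambda,0)|\le C\mu|h'|$ for $|h'|\le h_0$;
\item[\rm(iv)] $|\ln p_{T'}(\lambda,0)-\ln p_T(\lambda,0)|\le C\mu|\Lambda'-\Lambda|/b+o(1)$ if $\Lambda'-\Lambda\to0$.
\end{itemize}
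\end{lemma}

\begin{proof}
By \eqref{early}, $K\supset\{|\zeta|\le4h_0\omega\}$ for small $h_0$. Let $|h'|\le2h_0$. The variance bound in Lemma \ref{gauss} gives $|X[\psi]|\le C\omega\|\psi\|_2$, so $R_T(h')\ge R_-$.

For the upper bound, take $\psi=Mk(s)$ on $[0,1]^d\times[0,\frac14]$ and $\psi=0$ elsewhere. Then $\|\psi\|_2\le CM$, and $X[\psi]\ge c_1M$ on $[0,1]^d\times[\frac12,1]$. For $1-1/(2b)\le s\le1$ we have $\beta\ge b/e$ and $\omega\le2$. Hence \eqref{kaplan} on the unit cube forces an explosion if $M$ is a large constant. Thus $R_T(h')\le R_+$.

Let $K'=K-h'\omega$ and $q(\lambda,h')=\Psi(\lambda K')$ for the law of $X$, so that $p_T=1-\mathcal N(q)$. If $X[\psi]\notin K'$, the Hahn--Banach theorem gives a half-space that contains $K'$ and has $X[\psi]$ on its boundary. Therefore $q\le\lambda R_T(h')$. Conversely, for $0<\eta<1$ and $R'<R_T(h')$, convexity gives
\[
K'\supset\eta K'+(1-\eta)R'\mathcal B .
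\]
Since $\lambda\gg\sqrt{\ln B}$, Lemma \ref{gauss} shows that $\Psi(\eta\lambda K')\ge0$. Borell's inequality then yields $q\ge(1-\eta)\lambda R'$. We conclude that
\begin{equation}\label{q}
q(\lambda,h')=(1+o(1))\lambda R_T(h'),
\end{equation}
which proves (i).

By Ehrhard's inequality, $q$ is concave in $\lambda$ and concave in $h'$. Its derivative in $\lambda$ lies between the slopes of the chords over $[\lambda/2,\lambda]$ and $[\lambda,2\lambda]$. By \eqref{q}, it therefore equals $(1+o(1))R$ at $h'=0$. In the same way, $|\partial_{h'}q|\le C\lambda$ for $|h'|\le h_0$. The derivative of $-\ln(1-\mathcal N(q))$ is $(1+o(1))q$ as $q\to\infty$. This gives (ii) and (iii).

For (iv), let $\kappa=|\Lambda'-\Lambda|$, and denote by $b',\beta',X'$ the quantities for $T'$. The function $\phi(s)=\sqrt{b/b'}\,e^{-\kappa(1-s)}$ is nondecreasing, and
\[
\phi^2\beta'\le\beta,\qquad|\phi-1|\le C\kappa\,\omega^{1/2}/b .
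\]
If $v$ solves \eqref{aux}, then $\phi v$ is thus a supersolution for the coefficient $\beta'$ and the input $\phi\zeta$. By Lemma \ref{gauss}, outside an event of probability $e^{-c_1A^2\mu}$ we have $|X|\le A\lambda\omega^{1/2}$ and $|X'-X|\le A\lambda\kappa\omega/b$. In that case $\phi\,(X/\lambda+h'\omega)\ge X'/\lambda$ with $h'=CA\kappa/b$. Hence
\[
p_{T'}(\lambda,0)\le p_T(\lambda,h')+e^{-c_1A^2\mu}.
\]
The last term is negligible by (i) when $A$ is a large constant. We apply (iii) and then exchange $T$ and $T'$.
\end{proof}

\subsection{The Poisson limit}
Let $G(T)=p_T(1/\gamma,0)$. In the original variables, this is the probability that the Dirichlet problem
\begin{equation}\label{physaux}
\cL\bar w=a\bar w+(\bar w+Z)_+^3
\end{equation}
in a cube of side $B\sqrt T$ explodes by time $T$. Put
\[
\delta(T)=\Big(\mu\frac d{dT}\ln\gamma^2\Big)^{-1}\asymp\frac\tau\mu,\qquad n(T)=\Big(\frac{c\,\delta(T)}{B\sqrt T}\Big)^d .
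\]
For reference times with $\gamma^{-2}\asymp\mu$ we have
\begin{equation}\label{count}
\Lambda^\nu e^{2\Lambda}/b^2\asymp a^\nu/(\eps\mu),\qquad\ln n(T)\sim d\ln(\sqrt T/b)\sim\mu .
\end{equation}
The first relation is the definition of $\gamma$. For the second, note that $\mu=O(|\ln\eps|)$ and distinguish two cases.

If $\Lambda\le1$, then $T\asymp(\eps\mu)^{-1/\nu}$ and $a\le1/T$. So $\mu$ and $d\ln\sqrt T$ are both equivalent to $d|\ln\eps|/(2\nu)$.

If $\Lambda\ge1$, the first relation gives $\hat a\asymp a$ and $\Lambda=O(|\ln\eps|)$, with $\Lambda\asymp|\ln\eps|$ when $a\ge\eps^{1/4}$. Since $\sqrt T/b\asymp(a\Lambda)^{-1/2}$, the second relation follows.

Define $T_-<T_+$ by $\gamma^{-2}(T_-)=8\mu/R_-^2$ and $\gamma^{-2}(T_+)=\mu/R_+^2$. By Lemma \ref{ehrhard}(i), $nG\to0$ at $T_-$ and $nG\to\infty$ at $T_+$. We now fix $T$ as the infimum of the times in $[T_-,T_+]$ at which $nG\ge1$. We set
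\[
\delta=\delta(T),\qquad\ell=c\delta,\qquad\Gamma_\eps(\sigma)=n(T)\,G(T+\sigma\delta).
\]

\begin{lemma}\label{rate}
We have $\Gamma_\eps(0)\to1$. Uniformly for $|\sigma|\le2\sqrt\mu$ and $0\le\sigma'-\sigma\le1$,
\begin{align}
\ln\Gamma_\eps(\sigma')-\ln\Gamma_\eps(\sigma)&=(\sigma'-\sigma)\big(1+O(\Lambda/b^2)\big)+o(1),\label{rate1}\\
\ln\Gamma_\eps(\sigma')-\ln\Gamma_\eps(\sigma)&\ge c_1(\sigma'-\sigma)-o(1).\label{rate2}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{ehrhard}(ii) and (iv), $\ln(nG)$ changes by $o(1)$ over a time $o(\delta)$, and by $O(1)$ over a time $\delta$. Hence $\Gamma_\eps(0)\to1$, and $-\ln G\sim\mu$ on the whole range of $\sigma$. By (i), $R^2/(2\gamma^2)\sim\mu$ on this range. By (ii) and the definition of $\delta$, the change of $\gamma$ contributes $(1+o(1))(\sigma'-\sigma)$. By (iv), the remaining change is at most $C\mu a\delta(\sigma'-\sigma)/b+o(1)$. Since $\mu a\delta/b\asymp\Lambda/b^2$, this proves \eqref{rate1}.

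It remains to prove \eqref{rate2} when $\Lambda\asymp1$, which happens only in cases (N1) and (N2). Write $T_1=T+\sigma\delta$ and $T+\sigma'\delta=(1+\iota)T_1$, so that $\iota\asymp(\sigma'-\sigma)/\mu$. By parabolic scaling, $G((1+\iota)T_1)$ equals $G(T_1)$ computed with the parameters $a(1+\iota)$ and $\eps(1+\iota)^\nu$.

Replacing the coefficient $a(1+\iota)$ of $\bar w$ in \eqref{physaux} by $a$ lowers the solution. After rescaling with $\Lambda=aT_1$, we obtain \eqref{aux} with the input $\tilde\gamma(X+H)$, where
\[
\tilde\gamma=(1+\iota)^{\nu/2}\gamma(T_1),\qquad H=\sqrt{b/b'}\,e^{\iota\Lambda s}X'-X,\qquad\Lambda'=(1+\iota)\Lambda .
\]
The kernel of $H$ is $k(s')(e^{\iota\Lambda(s-s')}-1)P_{s-s'}\chi$, which is nonnegative. Since $\tilde\gamma\iota\sqrt{\ln B}=o(h)$, Lemma \ref{gauss} shows that $\tilde\gamma H\ge-h\omega$ on $Q\times[0,1]$ with probability $1-o(1)$. Pitt's inequality gives
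\[
G((1+\iota)T_1)\ge(1-o(1))\,p_{T_1}(1/\tilde\gamma,-h).
\]
Now \eqref{rate2} follows from Lemma \ref{ehrhard}(ii) and (iii).
\end{proof}

We can now identify the scales in Theorem \ref{main}(c). Recall \eqref{count}, and note that $\mu\asymp|\ln\eps|$ unless $\ln\fg\asymp|\ln\eps|$. It follows that $\Lambda\sim\frac12\ln\fg$ in (c1), that $\Lambda\to0$ in (c2), and that $\Lambda\asymp1$ in (c3). The stated values of $\delta$ follow from \eqref{dgamma}.

In (c2), Lemma \ref{ehrhard}(i) and (iv) allow us to replace $\Lambda$ by $0$ in $R$. Since $B\to\infty$, the quantity $R^2/2$ then converges to
\begin{equation}\label{defI}
I=\inf\big\{\tfrac12\|\psi\|_2^2:\ \text{for $\Lambda=0$ and some cube $Q$, $v_Q[X[\psi]]$ explodes by time }1\big\}.
\end{equation}
Thus $\eps T^\nu\sim\gamma^2\sim I/\mu$.

By Lemma \ref{rate}, $\Gamma_\eps(\sigma)\to e^\sigma$ in (c1) and (c2). In (c3) it gives subsequences along which $\Gamma_\eps\to\Gamma$, with $\ln\Gamma$ increasing and bi-Lipschitz. We work along such a subsequence.

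\begin{lemma}\label{hit}
Fix $A$, and let $\eps$ be small. Suppose that $v_\Omega[\zeta]$ first reaches the value $\mu^2$ at $(z_*,s_*)$. Let $Q_*$ be the cube of side $2g$ centred at $z_*$. If $|\zeta|\le A\omega$ on $Q_*\times[0,s_*]$, then $v_{Q_*}[\zeta+h\omega]$ explodes by time $s_*$.
\end{lemma}

\begin{proof}
Otherwise $v_{Q_*}[\zeta]\le C/h=o(\mu^2)$, by Lemma \ref{bound}. The difference $D=v_\Omega[\zeta]-v_{Q_*}[\zeta]$ satisfies $\cL D\le3\beta(\mu^2+A\omega)^2D$ where it is positive. Lemma \ref{local} gives $D(z_*,s_*)\le C\mu^2e^{C\mu^4-g^2/C}\to0$, a contradiction.
\end{proof}

We call \emph{blocks} the cubes of side $B^2$ centred on $(B^2+g)\mathbb Z^d$. We add a periodic family of \emph{corridor cubes} of side $B/2$, with $O(B^{d-1})$ of them per block. They are chosen so that every cube of side $2g$ lies in a block or in a corridor cube.

For a cube $Q$ of either kind, let $\ell r_Q$ be its centre in the original variables. Let $T+\delta\sigma_Q^\pm$ be the explosion time of $v_Q[\pm\gamma X+h\omega]$, also in the original variables. Put
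\[
\cR=\{(r,\sigma):\sigma\le S,\ |r|\le10(2S-\sigma)\},\qquad\Pi_\eps^\pm=\{(r_Q,\sigma_Q^\pm)\in\cR:\ |r_Q|\le\mu^2\}.
\]

\begin{proposition}\label{poisson}
The pair of finite configurations $(\Pi_\eps^+,\Pi_\eps^-)$ converges in law to $(\Pi^+\cap\cR,\Pi^-\cap\cR)$. With probability tending to one, every point of $\Pi_\eps^\pm$ comes from a block $Q$ such that:
\begin{itemize}
\item[\rm(i)] $v_Q[\pm\gamma X-2h\omega]$ explodes by time $T+\delta(\sigma_Q^\pm+o(1))$;
\item[\rm(ii)] $\pm\gamma X\ge-\mu^{-2/5}\omega$ within distance $g$ of $Q$, up to time $\bar s$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $-\sqrt\mu\le\sigma\le S$ and $T'=T+\sigma\delta$, so that $G(T')=e^{-\mu+o(\mu)}$. Call a cube of side $B\sqrt{T'/T}$ \emph{small}. The functions $m\omega$ for the reference times $T$ and $T'$ are comparable. By Lemma \ref{ehrhard}(iii), a small cube with input $\gamma X+O(h)\omega$ therefore explodes by time $T'$ with probability $(1+o(1))G(T')$.

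By Lemma \ref{gauss}, $\gamma|X-X^g|\le h\omega$ on a block, except with probability $e^{-\mu^2}$. So the same estimate holds with $X^g$ in place of $X$. We claim that, for any of these inputs,
\begin{equation}\label{block}
\bP(\text{a given block explodes by time }T')=(1+o(1))B^dG(T').
\end{equation}
A block contains $(1-o(1))B^d$ small cubes at mutual distance $g$. They are independent for $X^g$, and $B^dG(T')\to0$. This gives the lower bound.

For the upper bound, take $A$ large. Then $\gamma|X|\le A\omega$ near the block, except with probability $e^{-2\mu}$. By Lemma \ref{hit}, an explosion in the block implies one in a cube of side $2g$ centred in the block, with the input raised by $h\omega$. We can choose $(1+o(1))B^d$ small cubes such that each cube of this kind lies in one of them. This proves \eqref{block}.

There are $(1+o(1))n(T)B^{-d}$ blocks per unit volume in the variable $r$. By \eqref{block}, the mean number of them per unit volume that explode by time $T'$ is $(1+o(1))\Gamma_\eps(\sigma)$. Each corridor cube lies in a small cube, so the corresponding number for corridor cubes is $O(\Gamma_\eps(\sigma)/B)$. By \eqref{rate2}, the mean number of points of $\Pi^\pm_\eps$ with $\sigma\le-J$ is at most
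\[
C\sum_{j\ge J}j^de^{-c_1j}+C\mu^{2d}e^{-c_1\sqrt\mu}.
\]
We may therefore discard the corridor cubes and work in a bounded part of $\cR$.

For the inputs $\pm\gamma X^g$, the blocks are independent and identically distributed. The kernel of $X^g$ is nonnegative. By Pitt's inequality, the probability that a block explodes for both signs is at most the product of the two probabilities. The explosion points for these inputs thus converge to two independent Poisson processes of intensity $dr\,d\Gamma$.

With probability $1-o(1)$ we have $\gamma X-2h\omega\le\gamma X^g\le\gamma X+h\omega$ on all the blocks considered. The explosion times for these three inputs are then ordered. By \eqref{block} they have the same continuous limiting intensity. Hence, with probability $1-o(1)$, they differ by $o(\delta)$ for all points in $\cR$. This proves the convergence and (i).

Finally, the failure of (ii) for the plus sign is a decreasing event. It has probability $o(1)$, because $\gamma\sqrt{\ln B}=o(\mu^{-2/5})$. By Pitt's inequality, its probability given the explosion is also $o(1)$. The minus sign is symmetric.
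\end{proof}

\subsection{Regions without explosions}
We return to general $\theta$. Let
\[
\mathcal D=\{(x,t):0\le t\le T+S\delta,\ |x|\le S\ell+\delta+2(T+S\delta-t)\}.
\]
The variables $\sup_{\mathcal D}\gamma|X|/\omega$ are tight. Indeed, at time $s$ the rescaled radius of $\mathcal D$ is at most $Cn_0(1+\Lambda(1-s)_+)$, where $n_0=2+\sqrt T/b$. By \eqref{scalesab} and \eqref{count}, $\gamma^2\ln n_0=O(1)$. Apply Lemma \ref{gauss} to the cubes of side $Cn_02^j$, with $M=M_0+j$. A point of $\mathcal D$ lies in such a cube with $j+1\le C\omega^{1/2}$, and tightness follows.

It suffices to prove the theorem along a subsequence of any given sequence. By Skorokhod's theorem, we may therefore assume that the following hold almost surely for small $\eps$:
\begin{itemize}
\item[-] $\gamma|X|\le A\omega$ on $\mathcal D$, for a finite random $A\ge1$;
\item[-] if $\theta>0$, then $\gamma X(z,1+\sigma/\Lambda)\to Y(z)$ locally uniformly;
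\item[-] if $\theta=0$, all the conclusions of Proposition \ref{poisson}.
\end{itemize}
From now on we fix such a realization, and constants may depend on it. By \eqref{weights}, $Z\to0$ uniformly on $\mathcal D$. When $\theta>0$ we put $g=\delta^{3/4}/\sqrt T$, so that $g\to0$ and $g^2\Lambda\to\infty$.

Let $r_0$ be one of the points $r_i$. Write $x_0=\ell r_0$ and $S^\pm=S^\pm(r_0)$. Consider the cones
\[
\cC(\sigma_1,c')=\{(x,t):t\ge0,\ |x-x_0|<c'(T+\sigma_1\delta-t)\}.
\]
We say that a cone $\cC$ is \emph{$\pm$quiet} if $v_\cC[\pm\gamma X]\le\rho$ on $\cC$ for small $\eps$. Here $\rho=\mu^2$ if $\theta=0$, and $\rho$ is some constant if $\theta>0$. In both cases $m\rho\to0$.

\begin{lemma}\label{quiet}
If $\sigma_1<S^\pm\wedge S$, then $\cC(\sigma_1,c')$ is $\pm$quiet for some $c'\in(c,2)$.
\end{lemma}

\begin{proof}
Consider the plus sign, and first let $\theta=0$. The finitely many points of $\Pi^+\cap\cR$ satisfy $\sigma+|r-r_0|>\sigma_1$. So, for $c'$ close to $c$, the points of $\Pi_\eps^+$ stay at a positive distance from $\cC$ in the variables $(r,\sigma)$.

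Suppose that $v_\cC[\gamma X]$ reaches $\mu^2$. By \eqref{early}, this happens at a point with $T-t\le C\tau$, and hence with $|r|\le C\mu$. By Lemma \ref{hit}, a block or a corridor cube containing this point has exploded by then. This gives a point of $\Pi_\eps^+$ at distance $o(1)$ from $\cC$, a contradiction.

Now let $\theta>0$, so that $z=r$ and $s=1+\sigma/\Lambda$. For some $\eta>0$, the definition of $S^+$ gives $e^\sigma Y(r)_+\le1-4\eta$ on the set $\{\sqrt{3\theta}\,|r-r_0|\le\sigma_1-\sigma\}$. For $\theta=\infty$ this set is the half-line $r=r_0$, $\sigma\le\sigma_1$. By \eqref{early}, we can choose $J$ such that $v_\cC[\gamma X]\le\eta e^{-S}$ for $\sigma\le-J$. By \eqref{scalesab}, we can then choose $c'$ such that $e^\sigma Y_+\le1-3\eta$ on the part of $\cC$ where $\sigma\ge-J$.

Let $\rho=e^J\eta^{-1/2}+1$. Suppose that $v_\cC[\gamma X]$ first reaches $\rho$ at position $z_*$ and time $\sigma_*$. Put $H=Y(z_*)_++\eta e^{-S}$. Then $\gamma X\le H$ for $|z-z_*|\le g$ and $-J\le\sigma\le\sigma_*$. Let $\phi$ solve $d\phi/ds=\beta\phi^3$, with the value $\phi_0=H+\eta e^{-S}$ at $\sigma=-J$. We have
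\[
\phi^{-2}\ge\phi_0^{-2}-(b/\Lambda)e^{2\sigma},\qquad\phi_0e^{\sigma_*}\le1-\eta .
\]
Hence $\phi\le\rho-1$ up to time $\sigma_*$. The function $D=v_\cC[\gamma X]+H-\phi$ satisfies $\cL D\le C\beta D$ where it is positive. Since $g^2\Lambda\to\infty$, Lemma \ref{local} gives $D\le o(1)$ at $(z_*,\sigma_*)$. This is a contradiction.
\end{proof}

\section{Stage II}\label{sec:II}

\subsection{Fronts}
The function $U(x)=(1+e^{-4cx})^{-1/2}$ satisfies
\[
U'=2cU(1-U^2),\qquad\tfrac12U''+f(U)=cU' .
\]
It is the well known pushed front from $1$ to $0$; see \cite{vS}. We also need the standing front $\Theta$ from $-1$ to $1$. It solves $\Theta'=(1-\Theta^2)\sqrt{(1+2\Theta^2)/3}$, so that $\frac12\Theta''+f(\Theta)=0$. From these we build barriers in the manner of \cite{FM,AW}.

\begin{lemma}\label{apriori}
We have $|w|\le1+o(1)$ on $\cC(S,2)$.
\end{lemma}

\begin{proof}
Let $(x_1,t_1)\in\cC(S,2)$ and $\eta>0$. The cylinder $\{|x-x_1|<\delta\}\times[0,t_1]$ lies in $\mathcal D$. The function
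\[
\phi(x)=(d+3)\sqrt{\delta/(\delta^2-|x-x_1|^2)}
\]
satisfies $\Delta\phi\le\phi^5$ and is infinite on the lateral boundary. We have $f(1+q)\le-2q-q^5$ for $q\ge0$, and both $a$ and $Z$ tend to zero. So $1+\eta+\phi$ is a supersolution of \eqref{weq}. Finally, $\phi(x_1)\to0$. The lower bound is symmetric.
\end{proof}

In particular, $\cL w=f(w)+o(1)$ on $\cC(S,2)$.

\begin{lemma}\label{confine}
Let $\sigma_1\le S$, $c'\in(c,2)$ and $\eta>0$. If $\cC=\cC(\sigma_1,c')$ is $\pm$quiet, then
\[
\pm V\le v_\cC[\pm\gamma X]+o(1)\quad\text{on }\cC(\sigma_1-\eta,c).
\]
\end{lemma}

\begin{proof}
Consider the plus sign, and let $t_1=T+\sigma_1\delta$. The function $\bar w=m\,v_\cC[\gamma X]$ solves \eqref{physaux}, and $\bar u=\bar w+Z$ tends to zero uniformly. Let $D=w-\bar w$, so that $D\le1+o(1)$. Since $f(\bar u)\le\bar u_+^3$, wherever $D>0$ we have
\begin{equation}\label{Deq}
\cL D\le aD+f(\bar u+D)-f(\bar u)\le f(D)+o(1)D .
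\end{equation}

Let $R$ be a large constant and $\phi(x)=(|x-x_0|^2+R^2)^{1/2}$. Evaluate $U$ at $\phi(x)-c'(t_1-t)+R$. Then
\[
\cL U=f(U)+(c'-c)U'+\tfrac12U''R^2/\phi^2-\tfrac12U'\Delta\phi .
\]
Here $\Delta\phi\le d/R$ and $U''\ge-4cU'$. For $t\le t_1-\eta\delta$, the term $U''$ is negative only where $\phi\ge c'\eta\delta-R-1$. Hence $\cL U\ge f(U)+\frac12(c'-c)U'$ for such $t$.

Put $\lambda=c(c'-c)/3$ and $\bar D=\sqrt{1+\lambda}\,U$. Then
\[
\cL\bar D-f(\bar D)\ge\lambda\bar D\big[3(1-U^2)-U^2+2U^4\big]\ge\lambda\bar D .
\]
At time $0$ we have $D=0<\bar D$. On the lateral boundary of $\cC$ we have $\bar D\ge\sqrt{1+\lambda}\,U(R)>D$. By \eqref{Deq} there is no first contact point, so $D<\bar D$ for $t\le t_1-\eta\delta$.

On $\cC(\sigma_1-\eta,c)$ this gives $D\le Ce^{-2c(c'-c)(t_1-t)}$. There we also have $t_1-t\ge\eta\delta$ and $1/m\le C\delta e^{a(t_1-t)}$, because $\tau\le\delta^2$ and $a\delta=O(1)$. Therefore $D/m\le o(1)$.
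\end{proof}

\begin{lemma}\label{grow}
Let $0<\eta<1$ and $\sigma_0+2\eta\le S-1$. Suppose that $w\ge-o(1)$ on $\cC(\sigma_0+2\eta,c)$. Suppose also that there is a seed centred at $(x_*,t_*)\in\cC(\sigma_0,c)$, with $|x_*-x_0|=O(\delta)$. Then $u(x_0,T+\sigma\delta)\to1$ for $\sigma_0+\eta\le\sigma\le S-1$.
\end{lemma}

\begin{proof}
Let $\lambda>0$ be small, and write $\langle x\rangle=(1+|x|^2)^{1/2}$. We may assume that the seed has radius $o(\delta)$. For small $\lambda'>0$, the solution of $\phi'=f(\phi)-\lambda'$ with $\phi(0)=c_1\wedge\frac12$ exceeds $1-\lambda/2$ after a finite time. Apply Lemma \ref{local} to $\phi-w$. At a time $t_2=t_*+O(1)$, it gives $w\ge1-\lambda$ on a ball of diverging radius centred at $x_*$.

\emph{Moving the droplet to $x_0$.} Let $t_3=T+(\sigma_0+\eta)\delta$. Then $t_3-t_2\ge|x_*-x_0|/c+\eta\delta/2$. So the linear path $x(t)$ from $(x_*,t_2)$ to $(x_0,t_3)$ has speed at most $c-2\kappa$, for a constant $\kappa>0$ that does not depend on $\lambda$. Let $\varrho(t)$ grow linearly from $0$ to $\varrho_0=\kappa\eta\delta/2$ on $[t_2,t_3]$, so that $\varrho'\le\kappa$. Consider
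\[
\underline w=U\big(R+\varrho(t)-\langle x-x(t)\rangle\big)-\lambda\qquad\text{on }\{|x-x(t)|\le\varrho(t)+R'\},
\]
where $R$ is large and $U(R-R')<\lambda/2$. This tube lies in $\cC(\sigma_0+2\eta,c)$, so $\underline w<w$ on its parabolic boundary.

At a first contact point we would have $U\ge\lambda/2$ and
\[
f(U-\lambda)+o(1)=\cL w\le\cL\underline w\le f(U)-\kappa U'+C/R .
\]
The last term bounds the errors due to $\langle\cdot\rangle$: they are $O(1/R)$ where $\langle x-x(t)\rangle\ge R/2$, and elsewhere $U'$ and $U''$ are exponentially small in $R$.

On the other hand, $f(U-\lambda)-f(U)+2c\kappa U(1-U^2)$ is positive on $[\lambda/2,1]$ when $\lambda$ is small. For $U\le0.9$ this follows from $f(U-\lambda)-f(U)\ge-3\lambda U^2$. For $U\ge0.9$ it holds because $f'<0$ on $[0.85,1]$. For large $R$ there is therefore no contact. It follows that $w\ge1-2\lambda$ on $\{|x-x_0|\le\varrho_0\}$ at time $t_3$.

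\emph{Persistence.} Let $\kappa'=\kappa\eta/(8(S-\sigma_0))$. On the same ball, for $t_3\le t\le T+(S-1)\delta$, consider
\[
\underline w=\Theta\big(\varrho_0/2-\kappa'(t-t_3)-\langle x-x_0\rangle\big)-2\lambda .
\]
Note that $\kappa'(t-t_3)\le\varrho_0/4$. We have $\underline w<w$ at time $t_3$, and also on the lateral boundary by Lemma \ref{apriori}. Moreover $\cL\underline w=f(\Theta)-\kappa'\Theta'+o(1)$. Since $f'(\pm1)<0$, the quantity $f(\Theta-2\lambda)-f(\Theta)+\kappa'\Theta'$ is bounded below by a positive constant when $\lambda$ is small. So again there is no contact, and $w(x_0,t)\ge1-2\lambda-o(1)$. We let $\lambda\to0$ and use Lemma \ref{apriori}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{lemma}\label{seed}
Let $\eta>0$ and $S^++4\eta<S^-\wedge(S-1)$. Then $w\ge-o(1)$ on $\cC(S^++3\eta,c)$. Moreover, there is a seed centred in $\cC(S^++\eta,c)$, at distance $O(\delta)$ from $x_0$.
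\end{lemma}

\begin{proof}
By Lemmas \ref{quiet} and \ref{confine}, for some cone $\cC$,
\begin{equation}\label{below}
V\ge-v_\cC[-\gamma X]-o(1)\ge-\rho-1\quad\text{on }\cC(S^++3\eta,c).
\end{equation}
This proves the first claim. For the second we verify the hypotheses of Lemma \ref{ignite}. Wherever $V<0$ we have $u\le Z<1$, and so \eqref{Veq} gives
\begin{equation}\label{neg}
\cL(-V)\le\beta y_-^3 .
\end{equation}

\emph{The case $\theta=0$.} Let $Q$ be the block whose point in $\Pi_\eps^+$ converges to the minimizer in the definition of $S^+$. Let $s_1$ be the explosion time of $v_Q[\gamma X-2h\omega]$. By Proposition \ref{poisson}(i), the $g$-neighbourhood of $Q$ up to time $s_1$ lies in $\cC(S^++\eta,c)$. By (ii), $\gamma X\ge-h_1\omega$ there, with $h_1=\mu^{-2/5}$. Put
\[
D=-V-5h_1^3\int_0^s\beta\omega^3 .
\]
Where $D>0$ we have $y_-^3\le4|V|^3+4h_1^3\omega^3$. Hence $\cL D\le C\mu^4\beta D$ there, by \eqref{below} and \eqref{neg}. Lemma \ref{local} gives $V\ge-Ch_1^3$ on $Q\times[0,s_1]$, and so $y_-\le2h_1\omega$. Since $h_1^3=o(h)$, condition \eqref{ignhyp} holds. Also $\tau h^4\to\infty$, by \eqref{count}.

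\emph{The case $\theta>0$.} Let $r_*$ attain the minimum in $S^+$, with $r_*=r_0$ if $\theta=\infty$. Write $Y(r_*)=e^{-\sigma_*}$. Let $Q$ be the cube of side $g$ centred at $r_*$, and let $s_1=1+(\sigma_*+\eta/2)/\Lambda$. By \eqref{scalesab}, the $g$-neighbourhood of $Q$ up to time $s_1$ lies in $\cC(S^++\eta,c)$.

Fix first a large $J_0$, and then a small constant $h<Y(r_*)/2$. For $\sigma\ge-J_0$, the input $\gamma X-2h\omega$ is at least $H=Y(r_*)-3he^{J_0/10}$ on $Q$. Since $g^2\Lambda\to\infty$, inequality \eqref{kaplan} reads
\[
dF/d\sigma\ge-o(1)F+e^{2\sigma}(F+H)^3 .
\]
So $v_Q[\gamma X-2h\omega]$ explodes by the time $e^{2\sigma}=H^{-2}+e^{-2J_0}+o(1)$, which is before $s_1$.

Next fix $J$ with $16A^3e^{-17J/10}\le h/10$. For $\sigma\le-J$, \eqref{early} and \eqref{below} give $V\ge-h/8$, and thus $y_-\le2A\omega$. By \eqref{weights}, these times contribute at most $h/10$ to the integral in \eqref{ignhyp}.

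For $\sigma\ge-J$ we have $\gamma X\ge h$ near $Q$. Put $D=-V-h/8$. Where $D>0$ we have $y_-\le D$, so $\cL D\le C\beta D$ by \eqref{below} and \eqref{neg}. Lemma \ref{local} gives $V\ge-h/4$, and hence $y>0$, on $Q$ at these times. Thus \eqref{ignhyp} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The scales were identified in Section \ref{sec:I}, and the convergence of $Z$ is part of Lemma \ref{gauss}. Let $(r_0,\sigma)$ be one of the fixed points.

We first check that $S^+$, $S^-$ and $\sigma$ are almost surely distinct. This is clear in (a). In (c), the variables $S^\pm$ are independent and have continuous laws. In (b), the field $Y$ is ergodic and grows more slowly than any exponential, so $S^\pm$ are finite and the minima are attained. Decompose $Y$ into its regression on $Y(r_0)$ and an independent remainder. The covariance of $Y$ is positive. Given the remainder, $S^+$ is therefore strictly decreasing in $Y(r_0)$ and $S^-$ is strictly increasing, wherever they are finite. So ties have probability zero.

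If $\sigma<S^+\wedge S^-$, Lemmas \ref{quiet} and \ref{confine} give $|V|\le\rho+1$ at $(x_0,T+\sigma\delta)$. Hence $u\to0$ there. If $S^+<\sigma\wedge S^-$, take $\eta$ small and apply Lemma \ref{seed}, followed by Lemma \ref{grow} with $\sigma_0=S^++\eta$. They give $u\to1$. The remaining case is symmetric. Thus $u(\ell r_i,T+\delta\sigma_i)\to\mathcal P(r_i,\sigma_i)$ almost surely for every $i$.
\end{proof}

\begin{proof}[Proof of Remark \ref{rem:sign}]
In (a) the claim is immediate. In (b), the spectral density of $Y$ is positive, so the law of $Y(r)e^{-\sqrt{3\theta}|r|}$ has full support in $C_0(\R^d)$. The event $\{Y(0)>0,\ S^-(0)<S^+(0)\}$ therefore has positive probability. In (c), the variance of $X(0,1)$ is bounded below, and $X(0,1)-X^g(0,1)\to0$ in probability. The variable $X^g(0,1)$ is independent of $X^g$ on all blocks but one. Hence the sign of $Z(0,T)$ is asymptotically independent of $\Pi^\pm$.
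\end{proof}

\appendix
\section{Gaussian estimates}

\begin{proof}[Proof of Lemma \ref{gauss}]
Write $\|\cdot\|$ for the norm of $L^2(\R^d)$. Each field in the statement is a sum of at most two fields of the form
\[
H(z,s)=\int_0^s\!\!\int j(s')K_{s-s'}(z-z')\,\xi(dz',ds'),\qquad|j(s')|\le C\sqrt b\,e^{-\Lambda s'/2}.
\]
For some $\eta>0$ and all $|z|,t\le1$, the kernels satisfy $\int_0^{\bar s}\|K_s\|^2ds\le Ce^{\Lambda/100}$ and
\begin{gather}
\int_0^{\bar s}\|K_{s+t}(\cdot+z)-K_s\|^2ds+\int_0^t\|K_s\|^2ds\le Ce^{\Lambda/100}(|z|+t)^\eta,\label{A1}\\
\|K_s\|+\|\nabla K_s\|+\|\partial_sK_s\|\le C\qquad(\tfrac14\le s\le\bar s+1).\label{A2}
\end{gather}
We verify this for the three fields.

For $X$ we have $K_s=P_s\chi_T$. In cases (N1) and (N2), the bounds follow from Plancherel's identity, since $|\hat\chi(p)|^2$ is a multiple of $|p|^{\alpha-d}$ and $0<\alpha<2$. In case (N3), \eqref{A2} holds because $\chi_T$ has mass one. The other bounds hold because $\chi_T$ and its first two derivatives have norms at most $T^C=e^{o(\Lambda)}$.

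For the second field, $K_s=g^{\alpha/2}(1-\varphi(\cdot/g))P_s\chi_T$. Outside a fixed ball, $P_s\chi_T$ and its first two derivatives are $O(|z|^{-(d+\alpha)/2})$. So \eqref{A2} holds down to $s=0$, and this implies the other bounds.

For the third field, the functions $k$ for $\Lambda$ and $\Lambda'$ differ by at most $C(|\Lambda'-\Lambda|/b)\sqrt b\,e^{-\Lambda s'/2}$. In case (N3) there is a further term, with kernel $P_s(\chi_{T'}-\chi_T)$. The difference $\chi_{T'}-\chi_T$ is $|\Lambda'-\Lambda|/\Lambda$ times the rescaling of a function with bounded support and bounded $C^2$ norm. It is treated like $\chi_T$.

For $s\le1/2$ we have $\omega^{1/2}\ge e^{\Lambda/40}$ and $j^2\le Cb$. By \eqref{A1}, the field $e^{-\Lambda/40}H$ has bounded variance there, and its mean square increments are at most $C(|z|+t)^\eta$.

For $s\ge1/2$ the same bounds hold for $H$ itself. To see this, split the integral at $s'=1/4$. On the first part use \eqref{A2} and $\int j^2\le C$. On the second use \eqref{A1} and $j^2\le Cbe^{-\Lambda/4}$.

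Dudley's entropy bound and Gaussian concentration \cite{Ad} now give a uniform sub-Gaussian tail for the supremum over a unit cube. A union bound over unit cubes proves the first claim.

If $\Lambda\to\infty$, the increment bounds give tightness. The contribution of $s'>1/4$ tends to zero, and $2k(s')^2ds'$ converges to the unit mass at $0$. In case (N3) we also have $\chi_T\to\delta_0$. Hence the covariance of $\sqrt2X(z,1+\sigma/\Lambda)$ converges to that of $Y$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ad} R. J. Adler, \emph{An Introduction to Continuity, Extrema, and Related Topics for General Gaussian Processes}, IMS, 1990.
\bibitem{AC} S. M. Allen, J. W. Cahn, A microscopic theory for antiphase boundary motion and its application to antiphase domain coarsening, Acta Metall. 27 (1979), 1085--1095.
\bibitem{AW} D. G. Aronson, H. F. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, Adv. Math. 30 (1978), 33--76.
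\bibitem{Bi} K. Binder, Nucleation barriers, spinodals, and the Ginzburg criterion, Phys. Rev. A 29 (1984), 341--349.
\bibitem{Bo} C. Borell, The Brunn--Minkowski inequality in Gauss space, Invent. Math. 30 (1975), 207--216.
\bibitem{BVV} S. Brassesco, G. Valle, M. E. Vares, Onset of pattern formation for the stochastic Allen-Cahn equation, arXiv:2311.05526.
\bibitem{BCMR} H. Brezis, T. Cazenave, Y. Martel, A. Ramiandrisoa, Blow up for $u_t-\Delta u=g(u)$ revisited, Adv. Differential Equations 1 (1996), 73--90.
\bibitem{Ca} J. W. Cahn, Phase separation by spinodal decomposition in isotropic systems, J. Chem. Phys. 42 (1965), 93--99.
\bibitem{CPPV} P. Calderoni, A. Pellegrinotti, E. Presutti, M. E. Vares, Transient bimodality in interacting particle systems, J. Stat. Phys. 55 (1989), 523--577.
\bibitem{DOPT} A. De Masi, E. Orlandi, E. Presutti, L. Triolo, Glauber evolution with Kac potentials III: spinodal decomposition, Nonlinearity 9 (1996), 53--114.
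\bibitem{DPPV} A. De Masi, A. Pellegrinotti, E. Presutti, M. E. Vares, Spatial patterns when phases separate in an interacting particle system, Ann. Probab. 22 (1994), 334--371.
\bibitem{Eh} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, Math. Scand. 53 (1983), 281--301.
\bibitem{FM} P. C. Fife, J. B. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, Arch. Rational Mech. Anal. 65 (1977), 335--361.
\bibitem{FKN} M. Foondun, D. Khoshnevisan, E. Nualart, Instantaneous everywhere-blowup of parabolic SPDEs, arXiv:2305.08458.
\bibitem{Gi} G. Giacomin, Phase separation and random domain patterns in a stochastic particle model, Stochastic Process. Appl. 51 (1994), 25--62.
\bibitem{GSS} P. Groisman, S. Saglietti, N. Saintier, Metastability for small random perturbations of a PDE with blow-up, arXiv:1501.01724.
\bibitem{HLR} M. Hairer, K. L\^e, T. Rosati, The Allen--Cahn equation with generic initial datum, Probab. Theory Related Fields 186 (2023), 957--998.
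\bibitem{JM} W. A. Johnson, R. F. Mehl, Reaction kinetics in processes of nucleation and growth, Trans. AIME 135 (1939), 416--458.
\bibitem{Ka} S. Kaplan, On the growth of solutions of quasi-linear parabolic equations, Comm. Pure Appl. Math. 16 (1963), 305--330.
\bibitem{Li} M. A. Lifshits, \emph{Gaussian Random Functions}, Kluwer, 1995.
\bibitem{Pi} L. D. Pitt, Positively correlated normal variables are associated, Ann. Probab. 10 (1982), 496--499.
\bibitem{vS} W. van Saarloos, Front propagation into unstable states, Phys. Rep. 386 (2003), 29--222.
\bibitem{SS} R. H. Schonmann, S. B. Shlosman, Wulff droplets and the metastable relaxation of kinetic Ising models, Comm. Math. Phys. 194 (1998), 389--462.
\end{thebibliography}
\end{document}
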